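\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
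\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\title[Universality for Moduli of Fano Varieties]{Linear Systems of Cubics and \\ Universality for Moduli of Fano Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J45; Secondary 14D23, 14J50, 14L15.}

\begin{document}

\begin{abstract}
In characteristic zero the moduli stack of smooth Fano varieties is smooth, so Murphy's law fails for it. We show that its substacks are nevertheless as complicated as they can be. Over any Noetherian ring, a stack of finite type is isomorphic to a locally closed substack of the moduli stack of smooth Fano varieties if and only if it has affine stabilisers and the resolution property. Hypersurfaces of bidegree $(3,1)$ in products of two projective spaces suffice. It follows that every affine gerbe of finite type over a field is the residual gerbe of a smooth Fano variety, and that every flat affine group scheme of finite type over $\ZZ$ is the automorphism group scheme of a smooth Fano scheme over $\ZZ$.
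\end{abstract}

\maketitle

\section*{Introduction}

Smooth cubic hypersurfaces in $\PP^{v-1}$, $v \geq 4$, form one of the best-behaved families of Fano varieties. Over $\CC$ their moduli stack is separated and Deligne--Mumford, and its coarse space is affine. Now replace the single cubic by a base point free linear system $\Lambda$ of cubics, and the hypersurface by
\begin{equation}\label{eq:XL}
X_\Lambda=\{(x,f) \mid f(x)=0\} \subset \PP^{v-1} \times \PP(\Lambda).
\end{equation}
This is again a Fano variety. It is a projective bundle over $\PP^{v-1}$, so it is smooth however special $\Lambda$ may be.

We use this freedom to answer the following question: \emph{which stacks occur as locally closed substacks of the moduli stack $\cF$ of smooth Fano varieties?} For classifying stacks this is the problem of realising a group scheme as an automorphism group scheme. For gerbes over a field it is the problem of deciding how a variety can fail to descend to its field of moduli. For schemes it asks which bases carry families of pairwise non-isomorphic Fano varieties.

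Recall that a stack has the \emph{resolution property} if every coherent sheaf on it is a quotient of a vector bundle.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro1}
Let $\cS$ be an algebraic stack of finite type over a Noetherian ring. Then $\cS$ is isomorphic to a locally closed substack of $\cF$ if and only if it has affine stabilisers and the resolution property. The substack can be chosen so that all of its geometric points are of the form \eqref{eq:XL}.
\end{thm}

Gerbes over a field always have the resolution property, which gives the following.

\begin{thm}[Theorem \ref{thm:gerbe}]\label{thm:intro2}
Every gerbe of finite type over a field with affine stabilisers is the residual gerbe of a point of $\cF$.
\end{thm}

Vakil \cite{Vakil} showed that many moduli spaces have every singularity type defined over $\ZZ$. Nothing of the kind holds for Fano manifolds in characteristic zero, where $H^2(X,T_X)=0$ by Akizuki--Nakano vanishing. Bragg--Lieblich \cite{BL} proved a version of Murphy's law for the stack structure: every Deligne--Mumford gerbe over a field is a residual gerbe of the stack of curves, and of various other moduli stacks. Theorem \ref{thm:intro2} allows stabilisers that are positive-dimensional or non-reduced. For automorphism groups, Brion \cite{Brion} realised every connected algebraic group over a perfect field as the identity component of the automorphism group of a normal projective variety. Florence \cite{Florence} realised every linear algebraic group over a field as the full automorphism group scheme of a smooth blow-up of projective space. These results concern a single variety over a field. Theorem \ref{thm:intro1} holds in families, so it also solves the realisation problem over rings.

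\begin{thm}[Theorem \ref{thm:aut}]\label{thm:intro3}
A flat group scheme $G$ of finite type over a Noetherian ring $R$ is the automorphism group scheme of a smooth Fano scheme over $R$ if and only if $G$ is affine and $BG$ has the resolution property. If $R$ is a Dedekind domain, such as $\ZZ$, then every flat affine group scheme of finite type occurs.
\end{thm}

Our proof encodes a system of tensors in a single linear system of cubics. Encodings of this kind have a long history over fields. Gordeev--Popov \cite{GP} realised linear algebraic groups as automorphism groups of simple algebras. Agrawal--Saxena \cite{AS} reduced isomorphism of commutative algebras to equivalence of cubic forms. Futorny--Grochow--Sergeichuk \cite{FGS} reduced the classification of systems of tensors of order at most three to that of one trilinear tensor. We borrow this general idea but none of these results, because we need an encoding that is an immersion of stacks over $\ZZ$.

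\section*{Overview of results}

By a theorem of Totaro and Gross, the stacks in Theorem \ref{thm:intro1} are the quotients $[U/\GL_n]$ with $U$ quasi-affine. A Hilbert scheme argument shows that every substack of $\cF$ of finite type has this form. For the converse we construct a chain of immersions
\begin{equation}\label{eq:chain}
[U/\GL_n] \hookrightarrow \cR_D \hookrightarrow [B_1^s/\GL(N)] \hookrightarrow [\PP(T)/\Gamma] \hookrightarrow \cH \hookrightarrow \cF .
\end{equation}
We describe the terms from right to left.

\subsection*{Linear systems of cubics}
The stack $\cH$ classifies base point free linear systems of cubics up to projective equivalence. The two extremal contractions of $X_\Lambda$ recover $\Lambda$, and this makes $\cH$ an open substack of $\cF$.

Divide the variables into blocks $V_1,\dots,V_m$. Let $\Lambda$ be spanned by the monomials that involve some block at least twice, together with one further cubic $f$. Such a system has no base points, whatever $f$ is. The cubic $f$ amounts to a collection of tensors in the spaces $V_i \otimes V_j \otimes V_k$, and $[\PP(T)/\Gamma]$ is the stack of these collections. We show that the blocks can be read off from $\Lambda$ by linear algebra.

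\subsection*{Trilinear tensors}
Most of the components of $f$ are used to remove symmetry. Some vanish, in a pattern that labels the blocks. Others fix the relative scaling of the blocks, or identify each block with the dual of the next. What survives is a single module with an arbitrary finite list of bilinear operations. The stack of these is $[B_1^s/\GL(N)]$.

\subsection*{Bilinear diagrams}
Taking some of the operations to be idempotents, we obtain the stack $\cR_D$ of several vector bundles with bilinear maps between them. Symmetric powers, determinants and duals can all be expressed by such diagrams. This is enough to reach every quasi-affine $\GL_n$-scheme.

\section*{Plan of the paper}
Section \ref{sec:background} fixes conventions and proves that the conditions in Theorem \ref{thm:intro1} are necessary. The last two arrows of \eqref{eq:chain} are constructed in \S\ref{sec:cubics}, the middle one in \S\ref{sec:tensors}, and the first two in \S\ref{sec:diagrams}. The three theorems are deduced in \S\ref{sec:main}.

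\section{Quotient stacks and the moduli stack of Fano varieties}\label{sec:background}

We work over a Noetherian ring $R$. Stacks are algebraic and quasi-separated. For a vector bundle $E$ we write $\PP(E)$ for the scheme of lines in $E$, and $E \setminus 0$ for the complement of the zero section. A sub-bundle is a subsheaf that is locally a direct summand.

\subsection{Background on stacks}

\subsubsection{Immersions}
An immersion is an isomorphism onto a locally closed substack. Immersions are stable under composition and base change, and being an immersion can be checked on a smooth cover of the target. An immersion is a monomorphism, so it induces isomorphisms of automorphism group schemes.

\begin{lem}\label{lem:cancel}
If $g \circ f$ is an immersion and $g$ is representable by schemes, then $f$ is an immersion.
\end{lem}
\begin{proof}
The morphism $f$ is the composite of its graph, which is a base change of the diagonal of $g$, and a base change of $g \circ f$.
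\end{proof}

\subsubsection{Rank conditions}\label{sec:rank}
A map of vector bundles has \emph{constant rank} if its cokernel is locally free of constant rank. The condition that a map have a given constant rank is represented by a locally closed subscheme of the base, defined by minors. Over this subscheme the kernel is a sub-bundle, and its formation commutes with base change.

We will verify the condition as follows. If $\phi:E \to F$ kills a sub-bundle $K$, and $E/K \to F$ is injective on every fibre, then $\phi$ has constant rank and kernel $K$.

\subsubsection{The resolution property}
The next result was proved by Totaro for normal stacks and by Gross in general.

\begin{thm}[\cite{Totaro,Gross}]\label{thm:TG}
A quasi-compact and quasi-separated algebraic stack has affine stabilisers and the resolution property if and only if it is isomorphic to $[U/\GL_n]$ for some $n$ and some quasi-affine scheme $U$.
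\end{thm}

Such a presentation is the same thing as a quasi-affine morphism to $B\GL_n$. A stack of this form has affine diagonal. If it is of finite type over $R$, then so is $U$.

\subsection{The moduli stack}

\begin{mydef}
A \emph{smooth Fano scheme} over $S$ is a smooth proper morphism $X \to S$ with geometrically connected fibres such that $\omega_{X/S}^{-1}$ is ample on each fibre. We denote by $\cF$ the stack of smooth Fano schemes over $R$-schemes.
\end{mydef}

The usual argument with pluri-anticanonical embeddings shows that $\cF$ is an algebraic stack, locally of finite type over $R$. The same embeddings restrict its substacks.

\begin{prop}\label{prop:necessary}
Let $\cS$ be a stack of finite type with a monomorphism $\cS \to \cF$. Then $\cS \cong [U/\GL_n]$ with $U$ quasi-affine.
\end{prop}
\begin{proof}
The schemes $\GL_{n+1}/\GL_n$ and $\GL_{n+1}/(\GL_n \times \Gm)$ are affine. Hence the morphisms from $B\GL_n$ and $B(\GL_n \times \Gm)$ to $B\GL_{n+1}$ are affine. In particular $n$ can always be increased, so we may assume that $\cS$ is connected.

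Let $\pi:X \to \cS$ be the family. Choose $c$ such that $\omega_\pi^{-c}$ is very ample and has no higher cohomology on every fibre. Then $E=\pi_*\omega_\pi^{-c}$ is a vector bundle, of rank $n$ say. The embedding $X \subset \PP(E^\vee)$ defines morphisms
\[
\cS \longrightarrow [\Hilb/\GL_n] \longrightarrow [\Hilb/\PGL_n],
\]
where $\Hilb$ is the Hilbert scheme of $\PP^{n-1}$ for the relevant Hilbert polynomial.

An isomorphism between two families extends uniquely to the ambient projective bundles, so the composite is a monomorphism. It is therefore quasi-affine, by Zariski's Main Theorem. The second arrow is a $\Gm$-gerbe and so has affine diagonal. Thus the first arrow is quasi-affine.

Finally, $\Hilb$ has a $\GL_n$-linearised very ample line bundle. Its punctured affine cone $C$ is quasi-affine, and $[\Hilb/\GL_n]=[C/(\GL_n \times \Gm)]$. It follows that $\cS$ is quasi-affine over $B\GL_{n+1}$.
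\end{proof}

\section{Linear systems of cubics}\label{sec:cubics}

Let $V$ be a free $R$-module of rank $v \geq 4$, viewed as the module of linear forms on $\PP(V^\vee)$.

\subsection{The universal hypersurface}

Fix $r>v$. Let $\Gr^\circ$ be the open subscheme of the Grassmannian of rank $r$ sub-bundles $\Lambda \subset \Sym^3 V$ on which $\Lambda$ is base point free. Set
\[
\cH=[\Gr^\circ/\PGL(V)].
\]
For $\Lambda \in \Gr^\circ$, let $K$ be the kernel of the surjection $\Lambda \otimes \cO \to \cO(3)$ on $\PP(V^\vee)$. Then
\[
X_\Lambda=\PP(K) \subset \PP(V^\vee) \times \PP(\Lambda)
\]
is a smooth divisor of bidegree $(3,1)$. Write $h$ and $\xi$ for the restrictions to $X_\Lambda$ of $\cO(1,0)$ and $\cO(0,1)$. By adjunction the anticanonical class is $(v-3)h+(r-1)\xi$, which is ample. The construction is $\GL(V)$-equivariant and the scalars act trivially, so we obtain a morphism $\cH \to \cF$.

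\begin{lem}\label{lem:geometry}
Let $X=X_\Lambda$ be defined over an algebraically closed field.
\begin{enumerate}
\item $H^i(X,\cO)=0$ for $i>0$.
\item $H^0(X,h)=V$, $H^0(X,\xi)=\Lambda^\vee$, and $H^1(X,h)=H^1(X,\xi)=0$.
\item Every isomorphism $X_\Lambda \to X_{\Lambda'}$ preserves $h$ and $\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Push forward along the projective bundle $X \to \PP(V^\vee)$. The sheaves $\cO$, $h$ and $\xi$ have direct images $\cO$, $\cO(1)$ and $K^\vee$, and no higher direct images. There is an exact sequence
\[
0 \to \cO(-3) \to \Lambda^\vee \otimes \cO \to K^\vee \to 0,
\]
and $\cO(-3)$ has no cohomology because $v \geq 4$. This proves (1) and (2).

The classes $h$ and $\xi$ form a basis of $\Pic X$ and are nef. Neither is ample, because $\dim X=v+r-3$ exceeds both $v-1$ and $r-1$. So they are the primitive generators of the two rays of the nef cone. They cannot be interchanged, since $h^0(h)=v<r=h^0(\xi)$.
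\end{proof}

\begin{prop}\label{prop:open}
The morphism $\cH \to \cF$ is an open immersion.
\end{prop}
\begin{proof}
Let $A$ be an Artinian local $R$-algebra with algebraically closed residue field~$k$.

\begin{claim}
The functor $\cH(A) \to \cF(A)$ is an equivalence onto the full subcategory of those $X$ whose closed fibre comes from $\cH(k)$.
\end{claim}
\begin{proof}[Proof of Claim]
Take such an $X$. By Lemma \ref{lem:geometry}(1), the line bundles $h$ and $\xi$ lift to $X$, uniquely up to isomorphism, and $H^0(X,\cO)=A$. By (2), their modules of sections are free of ranks $v$ and $r$ and commute with reduction to $k$. We obtain a closed immersion
\[
X \hookrightarrow \PP(H^0(X,h)^\vee) \times \PP(H^0(X,\xi)^\vee).
\]
By (3), this is functorial for isomorphisms of $X$.

Since $X$ is flat and its closed fibre is a divisor of bidegree $(3,1)$, it is a relative Cartier divisor of bidegree $(3,1)$. Its equation is a map
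\[
H^0(X,\xi)^\vee \longrightarrow \Sym^3 H^0(X,h),
\]
unique up to a unit of $A$. Over $k$ this map is injective with base point free image. Its image is therefore a base point free sub-bundle $\Lambda$, and $X \cong X_\Lambda$.

If we start from $X_\Lambda$, then the construction returns $V \otimes A$ and $\Lambda$, by (2) and Nakayama's lemma. So it is a quasi-inverse.
\end{proof}

Let $S \to \cF$ be a smooth morphism from a scheme, and put $Y=\cH \times_\cF S$. By the claim, $Y(A)$ is equivalent to the set of points of $S(A)$ whose reduction lies in $Y(k)$. Hence $Y$ has trivial stabilisers and is an algebraic space. The morphism $Y \to S$ is locally of finite type. It is \'etale by the infinitesimal criterion, and it is injective on geometric points. It is therefore an open immersion.
\end{proof}

\subsection{Systems adapted to a decomposition}\label{sec:blocks}

Now suppose that
\[
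V=V_1 \oplus \cdots \oplus V_m,
\]
where $m \geq 3$ and each $V_i$ is a copy of $R^q$ with $q \geq 2$. A \emph{triple} is a three-element subset $\tau=\{i,j,k\}$ of $\{1,\dots,m\}$. Set
\[
Q_0=\bigoplus_i \Sym^2 V_i, \qquad V_\tau=V_i \otimes V_j \otimes V_k, \qquad T=\bigoplus_\tau V_\tau .
\]
Sorting monomials gives $\Sym^3 V=Q_0V \oplus T$. To a line $\ell \subset T$ we attach the linear system
\[
\Lambda_\ell=Q_0V \oplus \ell .
\]
It contains the cubes of the standard basis vectors of $V$, so it is base point free and its rank $r=\rk(Q_0V)+1$ is greater than $v$.

The map $\ell \mapsto \Lambda_\ell$ is equivariant for the subgroup
\[
\Gamma=H \rtimes S_m \subset \PGL(V), \qquad \text{where } H=\Bigl(\prod_i \GL(V_i)\Bigr)\big/\Gm .
\]

\begin{prop}\label{prop:blocks}
The morphism $[\PP(T)/\Gamma] \to \cH$ is an immersion.
\end{prop}
\begin{proof}
The base change of this morphism to $\Gr^\circ$ has source
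\[
Z=(\PGL(V) \times \PP(T))/\Gamma .
\]
\'Etale locally, a point of $Z$ is an unordered decomposition of $V$ into $m$ sub-bundles of rank $q$, together with a line in the corresponding bundle $T$. Here and below we suppress base change from the notation.

We impose five conditions on $\Lambda \in \Gr^\circ$, one after another.
\begin{enumerate}
\item The multiplication map
\[
\alpha:\Sym^2 V \to \Hom(V,\Sym^3V/\Lambda)
\]
has constant rank, with kernel $Q$ of rank $\rk Q_0$.
\item The map
\[
\beta:\End V \to \Hom(Q,\Sym^2V/Q)
\]
given by the action by derivations has constant rank, with kernel $\mathfrak h$ of rank $mq^2$.
\item The commutator map
\[
\gamma:\End V \to \Hom(\mathfrak h,\End V)
\]
has constant rank, with kernel $C$ of rank $m$.
\item The subalgebra $C \subset \End V$ is commutative and \'etale, and $V$ is a locally free $C$-module of rank $q$.
\item For the decomposition $V=\bigoplus V_i'$ given \'etale locally by the primitive idempotents of $C$, we have $Q=\bigoplus \Sym^2 V_i'$.
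\end{enumerate}
The first three conditions are locally closed, by \S\ref{sec:rank}. In (4), commutativity is a closed condition and the other two conditions are then open. Condition (5) is closed and does not depend on the order of the summands, so it descends. We have defined a locally closed subscheme $Z' \subset \Gr^\circ$.

Over $Z'$ we have $QV \subset \Lambda$ by (1), and $QV$ is a sub-bundle of rank $r-1$ by (5). So $\Lambda/QV$ is a line sub-bundle of $\Sym^3V/QV$. Together with the decomposition in (5), this defines a morphism $Z' \to Z$ over $\Gr^\circ$.

It remains to show that every point of $Z$ satisfies the five conditions, and that the decomposition recovered from it is the given one. The two morphisms between $Z$ and $Z'$ are then mutually inverse. The question is \'etale local, so we may assume that $\Lambda=\Lambda_\ell$. We use the criterion in \S\ref{sec:rank}.

The map $\alpha$ kills $Q_0$. Over a field, take a non-zero element $g=(g_{ij})$ of
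\[
\Sym^2V/Q_0=\bigoplus_{i<j} V_i \otimes V_j .
\]
Suppose that $g_{ij} \neq 0$, and choose $k \notin \{i,j\}$. For $x \in V_k$, the component of $xg$ in $V_{\{i,j,k\}}$ is $g_{ij} \otimes x$. So the image of $V_k\, g$ in $T$ has dimension $q \geq 2$ and is not contained in $\ell$. Thus $\alpha(g) \neq 0$, and (1) holds with $Q=Q_0$.

The map $\beta$ kills $\bigoplus \End V_i$. Over a field, take $\phi \in \ker \beta$, with blocks $\phi_{ji}:V_i \to V_j$. For $x,y \in V_i$ and $j \neq i$, the component of $\phi(xy)$ in $V_i \otimes V_j$ vanishes:
\[
x \otimes \phi_{ji}(y)+y \otimes \phi_{ji}(x)=0 .
\]
Since $q \geq 2$, for each $x \neq 0$ we can choose $y$ linearly independent of $x$. It follows that $\phi_{ji}=0$, in any characteristic. Thus (2) holds with $\mathfrak h=\bigoplus \End V_i$.

Over any field, the commutant of $\bigoplus \End V_i$ is spanned by the projections onto the $V_i$. This gives (3), (4) and (5), with the original decomposition.
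\end{proof}

\begin{rem}
The hypothesis $q \geq 2$ is needed in characteristic $2$. There the span of the squares of the vectors in a basis of $V$ does not depend on the basis.
\end{rem}

\section{Trilinear tensors}\label{sec:tensors}

Let $N$ be a free $R$-module of rank $q-1 \geq 1$, and put $M=Re \oplus N$. Let $\epsilon \in M^\vee$ be the linear form with $\epsilon(e)=1$ and $\epsilon(N)=0$. The group $\GL(N)$ acts on $M$, fixing $e$ and $\epsilon$. It therefore acts on the affine hyperplane
\[
B_1=\{b \in \Hom(M \otimes M,M) \mid \epsilon(b(e \otimes e))=1\}.
\]
Fix $s \geq 1$. We will embed $[B_1^s/\GL(N)]$ in the stack $[\PP(T)/\Gamma]$ of \S\ref{sec:blocks}, with $m=2s+6$.

\subsection{Four types of triples}

\begin{mydef}
The triples in $\{1,\dots,m\}$ are divided into four types.
\begin{itemize}
\item \emph{Type $0$:} $\{1,2,4\}$, and $\{i,i+1,i+2\}$ for $1 \leq i \leq m-2$.
\item \emph{Type $1$:} $\tau_i=\{i,i+1,k(i)\}$ for $1 \leq i \leq m-1$, where $k(i)=i+4$ if $i+4 \leq m$ and $k(i)=i-3$ otherwise.
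\item \emph{Type $2$:} $\sigma_j=\{2,4,2j+5\}$ for $1 \leq j \leq s$.
\item \emph{Type $3$:} all other triples.
\end{itemize}
\end{mydef}

The gaps between consecutive elements are $(1,2)$ or $(1,1)$ in type $0$, $(1,3)$ or $(3,1)$ in type $1$, and $(2,2j+1)$ in type $2$. So the listed triples are all distinct.

\begin{eg}
For $s=1$ we have $m=8$. The triples of type $0$ are
\[
124,\ 123,\ 234,\ 345,\ 456,\ 567,\ 678.
\]
Those of type $1$ are
\[
125,\ 236,\ 347,\ 458,\ 256,\ 367,\ 478.
\]
The only triple of type $2$ is $247$.
\end{eg}

We need two properties of this list.

\begin{lem}\label{lem:asym}
The only permutation of $\{1,\dots,m\}$ that preserves the set of triples of type $0$ is the identity.
\end{lem}
\begin{proof}
The index $m$ is the only one that lies in exactly one triple of type $0$, so it is fixed. That triple is $\{m-2,m-1,m\}$. The index $m-1$ lies in two triples of type $0$ and $m-2$ lies in three, so both are fixed.

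Suppose that $1 \leq i \leq m-3$ and that all larger indices are fixed. The only triples of type $0$ containing $\{i+1,i+2\}$ are $\{i,i+1,i+2\}$ and $\{i+1,i+2,i+3\}$. Hence $i$ is fixed.
\end{proof}

Let $I_3$ be the set of triples of type $3$.

\begin{lem}\label{lem:lattice}
Every index lies in a triple of type $3$, and the homomorphism
\[
\Gm^m/\Gm \longrightarrow \Gm^{I_3}/\Gm, \qquad (t_i) \longmapsto (t_it_jt_k)_{\{i,j,k\} \in I_3}
\]
is a closed immersion. Here both quotients are by the diagonal subgroup.
\end{lem}
\begin{proof}
The triples $\{1,3,5\}$, $\{3,5,m\}$ and $\{1,i,m\}$, $1<i<m$, all have type $3$. This gives the first statement.

For the second, we show that the map on character lattices is surjective. Let $\delta_1,\dots,\delta_m$ be the standard basis of $\ZZ^m$, and set $\delta_\tau=\sum_{i \in \tau}\delta_i$. The image is generated by the differences $\delta_\tau-\delta_{\tau'}$ with $\tau,\tau' \in I_3$. It contains
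\begin{gather*}
\delta_{\{1,i,m\}}-\delta_{\{1,j,m\}}=\delta_i-\delta_j \qquad (1<i,j<m),\\
\delta_{\{1,3,m\}}-\delta_{\{1,3,5\}}=\delta_m-\delta_5, \qquad
\delta_{\{1,5,m\}}-\delta_{\{3,5,m\}}=\delta_1-\delta_3 .
\end{gather*}
These generate the lattice of vectors with coordinate sum zero, which is the character lattice of $\Gm^m/\Gm$.
\end{proof}

\subsection{Removing the symmetry}

\begin{prop}\label{prop:tensors}
There is an immersion $[B_1^s/\GL(N)] \to [\PP(T)/\Gamma]$.
\end{prop}
\begin{proof}
Write points of $\PP(T)$ as $[f]$, with $f=(f_\tau)$. We pass to smaller locally closed substacks in three steps.

\smallskip
\emph{Step 1: permutations.} Let $P^\circ \subset \PP(T)$ be the open subscheme where $f_\tau$ is nowhere zero for every $\tau$ of type $1$, $2$ or $3$. Let $P_0 \subset P^\circ$ be the closed subscheme where $f_\tau=0$ for every $\tau$ of type $0$. Both are $H$-invariant.

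By Lemma \ref{lem:asym}, a permutation $w \neq 1$ carries some triple of type $0$ to a triple of another type. So $wP_0$ does not meet $P^\circ$. Hence
\[
\coprod_{w \in S_m} wP_0 \longrightarrow \bigcup_{w \in S_m} wP^\circ
\]
is a closed immersion, as one sees over each $wP^\circ$. Dividing by $\Gamma$ gives an immersion $[P_0/H] \to [\PP(T)/\Gamma]$.

\smallskip
\emph{Step 2: scalings.} Let $P_3$ be the open subscheme of $\PP(\bigoplus_{\tau \in I_3}V_\tau)$ where no component vanishes. Forgetting the other components gives an $H$-equivariant map $P_0 \to P_3$. Consider also the $H$-equivariant map
\[
\iota:\Bigl(\prod_i (V_i \setminus 0)\Bigr)\big/\Gm \longrightarrow P_3, \qquad (u_i) \longmapsto [(u_i \otimes u_j \otimes u_k)_{\{i,j,k\} \in I_3}].
\]
Its source is a torsor over $\prod_i \PP(V_i)$ under $\Gm^m/\Gm$. Its target is a torsor over $\prod_{\tau \in I_3}\PP(V_\tau)$ under $\Gm^{I_3}/\Gm$. The map between the bases is given by Segre embeddings, and it is a closed immersion because every index lies in a triple of type~$3$. The map between the tori is a closed immersion by Lemma \ref{lem:lattice}. Therefore $\iota$ is a closed immersion.

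The source of $\iota$ is the homogeneous space $H/H_1$. Here $H_1$ is the product over $i$ of the stabilisers in $\GL(V_i)$ of a basis vector $u_i$. A point of $P_0$ lying over $\iota(u)$ has a unique representative $f$ whose components of type $3$ are exactly the tensors $u_i \otimes u_j \otimes u_k$. Pulling $\iota$ back to $P_0$, we obtain a closed immersion
\[
\Bigl[\prod_{\tau \text{ of type } 1,2}(V_\tau \setminus 0)\Big/H_1\Bigr] \longrightarrow [P_0/H].
\]
The stack on the left classifies the following data:
\begin{itemize}
\item vector bundles $\cV_1,\dots,\cV_m$ of rank $q$;
\item a nowhere vanishing section $u_i$ of each $\cV_i$;
\item a nowhere vanishing section $f_\tau$ of $\bigotimes_{i \in \tau}\cV_i$ for each $\tau$ of type $1$ or $2$.
\end{itemize}

\smallskip
\emph{Step 3: identifying the blocks.} Impose the closed conditions that
\[
f_{\tau_i}=\omega_i \otimes u_{k(i)}, \qquad 1 \leq i \leq m-1,
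\]
for sections $\omega_i$ of $\cV_i \otimes \cV_{i+1}$. The $\omega_i$ are then unique. Next impose the open conditions that they be non-degenerate. There is now a unique way to identify $\cV_i$ with $\cV_1$ for odd $i>1$, and with $\cV_1^\vee$ for even $i$, so that every $\omega_i$ becomes the identity tensor.

Using these identifications, impose the closed conditions
\[
u_i=u_1 \quad (i \text{ odd}), \qquad u_i=u_2 \quad (i \text{ even}), \qquad u_2(u_1)=1 .
\]
Then $\cV_1=\cO u_1 \oplus \ker u_2$. So the data $(\cV_i,u_i,\omega_i)$ are equivalent to the single vector bundle $\ker u_2$ of rank $q-1$, with $u_1$ and $u_2$ in the roles of $e$ and $\epsilon$.

Only the tensors $f_{\sigma_1},\dots,f_{\sigma_s}$ remain. Each $\sigma_j$ has two even elements and one odd element, so $f_{\sigma_j}$ is a map $\cV_1 \otimes \cV_1 \to \cV_1$. Impose the closed conditions
\[
u_2\bigl(f_{\sigma_j}(u_1 \otimes u_1)\bigr)=1 .
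\]
A tensor satisfying this is automatically nowhere zero. The resulting stack is therefore $[B_1^s/\GL(N)]$.
\end{proof}

\section{Bilinear diagrams}\label{sec:diagrams}

\subsection{Diagrams and their stacks}

\begin{mydef}
A \emph{bilinear diagram} $D$ consists of positive integers $n_1,\dots,n_p$, with $p \geq 1$, and a finite list of \emph{arrows}
\[
(a,b,c) \in \{0,\dots,p\}^3 \setminus \{(0,0,0)\}.
\]
An arrow may be repeated. The stack $\cR_D$ classifies vector bundles $E_1,\dots,E_p$ of ranks $n_1,\dots,n_p$, together with a map $E_a \otimes E_b \to E_c$ for each arrow. Here $E_0=\cO$.
\end{mydef}

\begin{eg}
If $p=1$ and there are no arrows, then $\cR_D=B\GL_{n_1}$. An arrow $(0,0,c)$ is a section of $E_c$, and an arrow $(a,b,0)$ is a pairing between $E_a$ and $E_b$.
\end{eg}

\begin{prop}\label{prop:diagram}
For every bilinear diagram $D$ there is an immersion
\[
\cR_D \longrightarrow [B_1^s/\GL(N)],
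\]
where $\rk N=n_1+\cdots+n_p$ and $s$ is $p$ plus the number of arrows.
\end{prop}
\begin{proof}
Subtracting the invariant element $x \otimes y \mapsto \epsilon(x)\epsilon(y)e$ identifies $B_1$ equivariantly with the representation
\[
B_0=\{b \in \Hom(M \otimes M,M) \mid \epsilon(b(e \otimes e))=0\}.
\]
This has $\End N=\Hom(Re \otimes N,N)$ as a direct summand.

Require the first $p$ of the $s$ operations to lie in $\End N$ and to be orthogonal idempotents of ranks $n_1,\dots,n_p$ with sum the identity. This is a locally closed condition. A vector bundle with such idempotents is the same thing as a tuple $E_1,\dots,E_p$. The bundle associated to $B_0$ now splits as
\[
\bigoplus_{(a,b,c) \neq (0,0,0)} \Hom(E_a \otimes E_b,E_c).
\]
Index the remaining operations by the arrows of $D$, and require each to lie in the summand given by its arrow. This is a closed condition, and it cuts out $\cR_D$.
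\end{proof}

\subsection{Adjoining vector bundles}

Given an immersion $\cS \to \cR_D$, we call the pullbacks to $\cS$ of $E_0,\dots,E_p$ its \emph{members}.

\begin{lem}\label{lem:adjoin}
Let $\cS \to \cR_D$ be an immersion, and let $F$ be a vector bundle of constant positive rank on $\cS$. Suppose that $F$ is either
\begin{enumerate}
\item a quotient of a finite direct sum $\bigoplus_t E_{a_t} \otimes E_{b_t}$ of tensor products of members, or
\item the dual of a member $E_a$.
\end{enumerate}
Then there is an immersion $\cS \to \cR_{D'}$ whose members are the old members together with $F$.
\end{lem}
\begin{proof}
Add the index $p+1$ to $D$, with $n_{p+1}=\rk F$. In case (1) add the arrows $(a_t,b_t,p+1)$, and in case (2) add the arrow $(a,p+1,0)$. Call the result $D'$. The given surjection or pairing lifts $\cS \to \cR_D$ to $\cR_{D'}$.

The lift lands in the open substack where the new maps are jointly surjective, respectively where the new pairing is perfect. In case (1) this open substack is a Grassmann bundle over $\cR_D$. In case (2) it maps isomorphically to $\cR_D$. Now apply Lemma \ref{lem:cancel}.
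\end{proof}

\subsection{Quasi-affine quotients}

Let $E$ be the standard representation of $\GL_n$. For $d,k \geq 1$ set
\[
L_{d,k}=\bigoplus_{j=0}^d \Sym^j(E^{\oplus n}) \otimes (\det E^\vee)^{\otimes k}.
\]
The next lemma is the standard linearisation argument, in a form that works over any ring.

\begin{lem}\label{lem:linearise}
Let $U$ be a quasi-affine scheme of finite type with an action of $\GL_n$. There is an equivariant immersion $U \to L_{d,k}^{\oplus t}$ for some $d$, $k$ and $t$.
\end{lem}
\begin{proof}
For any $R$-algebra $A$, the determinant is a non-zero-divisor in $A[x_{ij}]$. We can therefore identify $L_{d,k} \otimes A$ with the submodule
\[
{\det}^{-k} \cdot A[x_{ij}]_{\leq d} \subset A[\GL_n],
\]
on which $\GL_n$ acts by right translation. These submodules form a directed system with union $A[\GL_n]$.

Choose functions $y_1,\dots,y_t$ that define an immersion $U \to \Aff^t$. Since $R[\GL_n]$ is flat over $R$, the ring of functions on $\GL_n \times U$ is $A[\GL_n]$ with $A=H^0(U,\cO)$. So for suitable $d$ and $k$, all of the functions $(g,u) \mapsto y_i(gu)$ lie in $L_{d,k} \otimes A$. They define a morphism
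\[
\phi:U \longrightarrow L_{d,k}^{\oplus t}, \qquad u \longmapsto \bigl(g \mapsto y_i(gu)\bigr)_{i=1}^t .
\]
This is equivariant, because $\phi(g'u)(g)=\phi(u)(gg')$. Its composite with evaluation at $g=1$ is the immersion $(y_1,\dots,y_t)$. By Lemma \ref{lem:cancel}, $\phi$ is an immersion.
\end{proof}

\begin{prop}\label{prop:quotient}
Let $U$ be as in Lemma \ref{lem:linearise}. There is an immersion $[U/\GL_n] \to \cR_D$ for some bilinear diagram $D$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:linearise} it suffices to treat $U=W$, where $W=L_{d,k}^{\oplus t}$.

Start from the identification of $B\GL_n$ with the stack of a diagram without arrows. Its members are $\cO$ and $E$. Using Lemma \ref{lem:adjoin}, adjoin in turn:
\begin{itemize}
\item the dual $E^\vee$;
\item the bundles $\bigwedge^j E^\vee$ for $j \leq n$, each a quotient of $\bigwedge^{j-1}E^\vee \otimes E^\vee$;
\item the tensor powers of $\det E^\vee$, up to the $k$th;
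\item the bundles $\Sym^j(E^{\oplus n})$ for $j \leq d$, each a quotient of the direct sum of $n$ copies of $\Sym^{j-1}(E^{\oplus n}) \otimes E$;
\item the bundle $W$, which is a direct sum of tensor products of pairs of members.
\end{itemize}
This gives an immersion $B\GL_n \to \cR_{D'}$ with $W$ as a member, say $W=E_c$. Let $D$ be obtained from $D'$ by adding the arrow $(0,0,c)$. Then
\[
[W/\GL_n]=B\GL_n \times_{\cR_{D'}} \cR_D,
\]
so $[W/\GL_n] \to \cR_D$ is a base change of an immersion.
\end{proof}

\section{Universality, gerbes and automorphism group schemes}\label{sec:main}

\begin{thm}\label{thm:main}
Let $\cS$ be a stack of finite type over a Noetherian ring $R$. The following are equivalent.
\begin{enumerate}
\item There is an immersion $\cS \to \cF$ that factors through $\cH$, for some $v$ and $r$.
\item There is an immersion $\cS \to \cF$.
\item There is a monomorphism $\cS \to \cF$.
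\item $\cS \cong [U/\GL_n]$ with $U$ quasi-affine.
\item $\cS$ has affine stabilisers and the resolution property.
\end{enumerate}
\end{thm}
\begin{proof}
The implications $(1) \Rightarrow (2) \Rightarrow (3)$ are immediate. Proposition \ref{prop:necessary} gives $(3) \Rightarrow (4)$, and Theorem \ref{thm:TG} gives $(4) \Leftrightarrow (5)$. For $(4) \Rightarrow (1)$, compose the immersions of Propositions \ref{prop:quotient}, \ref{prop:diagram}, \ref{prop:tensors}, \ref{prop:blocks} and \ref{prop:open}. This is the chain \eqref{eq:chain}.
\end{proof}

\begin{eg}
A quasi-projective scheme $S$ is the quotient of its punctured affine cone by $\Gm$. So $S$ is a locally closed substack of $\cF$, even if it is complete, singular or non-reduced. In particular, $S$ is the base of a family of pairwise non-isomorphic smooth Fano varieties with trivial automorphism group schemes. The same holds for the affine line with doubled origin, which is the quotient of $\Aff^2 \setminus 0$ by $\Gm$ acting with weights $(1,-1)$.
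\end{eg}

The \emph{residual gerbe} of a point $x$ of a stack is the unique reduced, locally Noetherian stack with a single point that maps monomorphically to the given stack with image $x$.

\begin{thm}\label{thm:gerbe}
Let $R=k$ be a field, and let $\cG$ be a gerbe of finite type over $k$ with affine stabilisers. Then $\cG$ is the residual gerbe of a point of $\cF$.
\end{thm}
\begin{proof}
There is a finite extension $k'/k$ with a faithfully flat morphism $\Spec k' \to \cG$. Hence $\cG$ is reduced and has a single point, and every coherent sheaf on $\cG$ is locally free. In particular $\cG$ has the resolution property. Theorem \ref{thm:main} gives an immersion $\cG \to \cF$, which identifies $\cG$ with the residual gerbe of its image.
\end{proof}

\begin{thm}\label{thm:aut}
Let $G$ be a flat group scheme of finite type over a Noetherian ring $R$. There is a smooth Fano scheme $X$ over $R$ with $\Aut_{X/R} \cong G$ if and only if $G$ is affine and $BG$ has the resolution property. If $R$ is a field or a Dedekind domain, then this holds whenever $G$ is affine.
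\end{thm}
\begin{proof}
Suppose that $G$ is affine and that $BG$ has the resolution property. Theorem \ref{thm:main} gives an immersion $BG \to \cF$. The image of the trivial torsor is a smooth Fano scheme over $R$ with automorphism group scheme $G$.

Conversely, suppose that $G=\Aut_{X/R}$. Twisting $X$ by $G$-torsors defines a monomorphism $BG \to \cF$. By Theorem \ref{thm:main}, $BG$ has the resolution property and is of the form $[U/\GL_n]$ with $U$ quasi-affine. So its diagonal is affine, and $G$ is affine.

For the last statement, let $G$ be flat and affine over a Dedekind domain. Serre \cite[\S2.2]{Serre} proved that every representation of $G$ that is finitely generated over $R$ is a quotient of one that is finitely generated and projective over $R$. This is the resolution property for $BG$. Over a field there is nothing to prove.
\end{proof}

\begin{rem}
In characteristic zero the immersion in Theorem \ref{thm:main} cannot be open unless $\cS$ is smooth, because $\cF$ is smooth. The varieties that we construct have Picard rank two and large dimension. We make no claim about their K-stability, and we do not know which stacks occur in Picard rank one.
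\end{rem}

\end{document}
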